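\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ex}{\mathbb{E}}

\title{On the size of exceptional strongly regular graphs\\ with smallest eigenvalue $-m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1979, Neumaier gave an explicit form of a theorem of Sims: a primitive strongly regular graph with smallest eigenvalue $-m$ is a Latin square graph, a Steiner graph, or has its order bounded by a polynomial in $m$. In this paper, we determine the least possible degree of such a polynomial. We show that a graph outside the two families has second largest eigenvalue $O(m^3)$, valency $O(m^4)$ and $O(m^6)$ vertices. The previous bounds were $O(m^5)$, $O(m^6)$ and $O(m^8)$, and all three new exponents are best possible.
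\end{abstract}

\section{Introduction}
Throughout, graphs are finite and have no loops or multiple edges. Undefined terms are explained in Section~\ref{sec:def} or in \cite{bcn,bvm}.

Let $\Gamma$ be a primitive strongly regular graph with parameters $(v,k,\lambda,\mu)$ and distinct eigenvalues $k>\theta>-m$. We call $\Gamma$ \emph{exceptional} if it is neither a Latin square graph nor a Steiner graph. Sims showed that for each $m$ only finitely many graphs are exceptional (see \cite[Theorem~8.6.4]{bvm}). Building on work of Bruck \cite{bruck} and Bose \cite{bose}, Neumaier \cite{neumaier} made this explicit by means of two inequalities. The \emph{$\mu$-bound} states that $\mu\le m^3(2m-3)$, and the \emph{claw bound} gives $\theta=O(m^2\mu)$ for exceptional graphs. Together they yield $v<m^{10}$, as worked out in \cite[Section~2]{kagl}.

Koolen, Lv, Markowsky and Park \cite{klmp}, extending a result of Metsch \cite{metsch}, improved the claw bound to $\theta=O(m\mu)$; see also Babai and Wilmes \cite{bw}. Combined with the $\mu$-bound, this gives
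\[
\theta=O(m^5),\qquad k=O(m^6),\qquad v=O(m^8)
\]
for exceptional graphs. These are the best bounds in terms of $m$ that we know of. Estimates of this kind are used in isomorphism testing \cite{spielman}, in the proof that large connected strongly regular graphs are Hamiltonian \cite{pyber}, and in the study of distance-regular graphs \cite{kagl}. They leave the following problem open.

\begin{problem}\label{prob}
Determine the order of growth, as $m\to\infty$, of the largest values of $\theta$, $k$ and $v$ among the exceptional strongly regular graphs with smallest eigenvalue at least $-m$.
\end{problem}

Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma$ be a primitive strongly regular graph with $v$ vertices and distinct eigenvalues $k>\theta>-m$. Then one of the following holds:
\begin{enumerate}
\item[(1)] $\Gamma$ is a Latin square graph.
\item[(2)] $\Gamma$ is a Steiner graph.
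\item[(3)] $\theta\le 10^6m^3$, \ $k\le 2\cdot 10^6m^4$ \ and \ $v\le 5\cdot 10^6m^6$.
\end{enumerate}
\end{theorem}

The matching examples are known graphs, namely the twisted Grassmann graphs of van Dam and Koolen \cite{dk} with diameter two.

\begin{proposition}\label{sharp}
For every prime power $q$ there is an exceptional strongly regular graph with
\[
m=q+1,\quad \theta=q^3+q^2-1,\quad k=q(q+1)(q^2+q+1),\quad v=(q^2+1)\frac{q^5-1}{q-1}.
\]
\end{proposition}

For $m\ge3$ we may take $q$ to be a power of $2$ with $m/3\le q\le m-1$. Hence the three orders of growth in Problem~\ref{prob} are exactly $m^3$, $m^4$ and $m^6$. We have not optimized the constants in Theorem~\ref{main}, and for $m$ up to a few hundred the earlier bounds are numerically better.

The theorem can also be read as a bound on the eigenvalues in terms of the valency.

\begin{corollary}\label{eig}
Let $\Gamma$ be an exceptional strongly regular graph with $v$ vertices and distinct eigenvalues $k>\theta>-m$. Then
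\[
\theta\le\min\{32k^{3/4},\ 14kv^{-1/6}\}.
\]
If the complement of $\Gamma$ is also exceptional, then $m\le\min\{64k^{3/4},\ 28kv^{-1/6}\}$.
\end{corollary}

By Proposition~\ref{sharp}, neither exponent in the bound on $\theta$ can be improved. Pyber \cite{pyber} had derived pseudo-randomness of such graphs from Neumaier's inequalities. For larger diameter we obtain the following.

\begin{corollary}\label{local}
Let $\Gamma$ be a distance-regular graph with diameter at least $3$, valency $k$ and second largest eigenvalue $\theta_1$, and put $b=\frac{b_1}{\theta_1+1}$. If some local graph of $\Gamma$ is an exceptional strongly regular graph, then $k\le 5\cdot10^6(b+1)^6$.
\end{corollary}

We now describe the method and its origins. Our starting point is the work of Lv and Koolen \cite{lk} on geometric distance-regular graphs of diameter at least three. They show that long lines force a partial geometry, to which an inequality of Neumaier applies. Following \cite{gkp}, they also restrict the way large cliques meet vertices and each other by positive semidefiniteness, in particular in the standard representation for the second largest eigenvalue \cite[Section~3]{lk}. We use these ideas in a situation where no lines are given, and where $\mu$ is too large for claw arguments to produce any. We construct vertex sets that behave like long lines, bound their intersections in the standard representation, and conclude that $\mu\le 2m^2$. At that point \cite{klmp} supplies the partial geometry and the application of Neumaier's inequality.

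The new step is the construction of these sets. If $\theta$ is much larger than $m^3$, then the Norton algebra \cite{cgs} on the $\theta$-eigenspace is nearly associative. We deduce that it has many approximate idempotents, and these are close to characteristic vectors of sets. Two earlier arguments are related to this step. Bondarenko, Prymak and Radchenko \cite{bpr} used positivity in degree four to bound the number of $4$-cliques from below, and Lemma~\ref{assoc} is an estimate of the same kind. Jin, Milojevi\'c, Tomon and Zhang \cite{jmtz} used entrywise products to show that a graph on $v$ vertices with smallest eigenvalue at least $-v^{1/4-\varepsilon}$ differs from a disjoint union of cliques in $o(v^2)$ edges.

The paper is organized as follows. Section~\ref{sec:def} collects definitions and known results. In Section~\ref{sec:norton}, we show that the Norton algebra is nearly associative, and in Section~\ref{sec:idem}, we find its approximate idempotents. In Section~\ref{sec:lines}, we turn them into vertex sets and bound $\mu$. Section~\ref{sec:twisted} contains the proof of Proposition~\ref{sharp}. Theorem~\ref{main} and its corollaries are proved in Section~\ref{sec:proof}.

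\section{Definitions and preliminaries}\label{sec:def}
Let $\Gamma$ be a graph with vertex set $V$ and adjacency matrix $A$. The \emph{local graph} at a vertex is the subgraph induced on its neighbours. We write $I$ for an identity matrix, $J$ for the all-ones matrix, $\one$ for the all-ones vector, and $\one_S$ for the characteristic vector of $S\subseteq V$. Elements of $\mathbb R^V$ are regarded as functions on $V$ and are multiplied pointwise. Vectors, matrices and tensors carry the standard inner product, so $\|\cdot\|^2$ is always the sum of the squares of the entries.

\subsection{Strongly regular graphs}
A $k$-regular graph on $v$ vertices is \emph{strongly regular} with parameters $(v,k,\lambda,\mu)$ if adjacent vertices have $\lambda$ common neighbours and distinct nonadjacent vertices have $\mu$ common neighbours. It is \emph{primitive} if $v>1$ and both the graph and its complement are connected. In that case $\mu\geq1$, and there are three distinct eigenvalues $k>\theta>-m$, where $\theta>0$ and $m>1$. They satisfy
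\begin{equation}\label{par}
k=\mu+\theta m,\qquad \lambda=\mu+\theta-m,\qquad v\mu=(k-\theta)(k+m);
\end{equation}
see \cite[Theorem~1.3.1]{bcn}. The complement has nontrivial eigenvalues $m-1$ and $-\theta-1$. The numbers $\theta$ and $m$ are integers, except possibly for \emph{conference graphs}, which have $\theta=m-1$, $k=2m(m-1)$ and $v=(2m-1)^2$.

A \emph{Latin square graph} is the point graph of a net with $m$ parallel classes. A \emph{Steiner graph} has as vertices the blocks of a $2$-$(s,m,1)$-design, two blocks being adjacent when they meet. A primitive graph in either family has smallest eigenvalue $-m$, and each of its edges lies in a clique of order $1+k/m$.

\subsection{The $\mu$-bound and the claw bound}
Apart from the facts above, the proof of Theorem~\ref{main} relies only on the following two results.

\begin{theorem}[cf.~{\cite[Theorem~3.1]{neumaier}}]\label{mubound}
A primitive strongly regular graph with integral smallest eigenvalue $-m$ satisfies $\mu\le m^3(2m-3)$.
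\end{theorem}

\begin{theorem}[cf.~the main theorem of \cite{klmp}]\label{claw}
Let $\Gamma$ be a primitive strongly regular graph with smallest eigenvalue $-m$ that is not a conference graph. If
\[
\lambda>\tfrac83m(\mu-1)-\tfrac23\mu+3m-\tfrac{10}3,
\]
then $\Gamma$ is a Latin square graph or a Steiner graph.
\end{theorem}

Since $\theta=\lambda-\mu+m$, an exceptional graph that is not a conference graph therefore satisfies
\begin{equation}\label{claw2}
\theta<\tfrac83m\mu+\tfrac43m\le 4m\mu .
\end{equation}

\subsection{The standard representation and the Norton algebra}\label{sec:rep}
Let $\Gamma$ be a primitive strongly regular graph. Let $E$ be the orthogonal projection onto the $\theta$-eigenspace, and let $f$ be its rank. Put
\[
n=\theta+m,\qquad \alpha=\frac{k+m}{v}=\frac{\mu}{k-\theta},\qquad G=A+mI-\alpha J .
\]
Comparing eigenvalues gives $G=nE$, and taking traces gives
\begin{equation}\label{trace}
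nf=v(m-\alpha).
\end{equation}
Hence there are vectors $\overline x\in U=\mathbb R^f$, for $x\in V$, such that
\begin{equation}\label{frame}
\langle\overline x,\overline y\rangle=G_{xy},\qquad \sum_{x\in V}\overline x\,\overline x^{\top}=nI .
\end{equation}
Up to scaling, $x\mapsto\overline x$ is the \emph{standard representation} with respect to $\theta$. For $a\in U$, define $F_a\in\mathbb R^V$ by $F_a(z)=\langle a,\overline z\rangle$. Then $F_a$ lies in the $\theta$-eigenspace, and $\langle F_a,F_b\rangle=n\langle a,b\rangle$.

The \emph{Norton algebra} is the space $U$ with the commutative product
\[
a\star b=\frac1n\sum_{z\in V}F_a(z)F_b(z)\,\overline z .
\]
Equivalently, $F_{a\star b}=E(F_aF_b)$. We write $L_a$ for the symmetric matrix of the map $b\mapsto a\star b$, and $L_x$ for $L_{\overline x}$. The symmetric tensor $T=\frac1n\sum_z\overline z\otimes\overline z\otimes\overline z$ is also regarded as a trilinear form. Thus
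\begin{equation}\label{LT}
L_a=\frac1n\sum_{z}F_a(z)\,\overline z\,\overline z^{\top},\qquad
T(a,b,c)=\langle a\star b,c\rangle=\frac1n\sum_zF_a(z)F_b(z)F_c(z).
\end{equation}

Let $Z$ be the linear map from $\mathbb R^V$ to the $f\times f$ matrices given by $Zh=\sum_zh(z)\overline z\,\overline z^{\top}$. Its adjoint is given by $(Z^*Y)(z)=\langle\overline z,Y\overline z\rangle$, and $H=Z^*Z$ has entries $G_{xy}^2$. Put $\kappa=m(m-1)$. Checking the three kinds of entries, we find
\[
H=(1-2\alpha)G+\alpha(1-\alpha)J+\kappa I .
\]
So the eigenvalues of $H$ on the eigenspaces of $A$ for $k$, $\theta$ and $-m$ are $\beta v$, $\gamma n$ and $\kappa$, respectively, where
\begin{equation}\label{bg}
\beta=\alpha(1-\alpha)+\frac\kappa v=\frac{n(m-\alpha)}{v},\qquad \gamma=1-2\alpha+\frac\kappa n .
\end{equation}
The second expression for $\beta$ holds because the row sums of $H$ are the diagonal entries of $G^2=nG$.

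\section{Restrictions on the Norton algebra}\label{sec:norton}
In Sections~\ref{sec:norton}--\ref{sec:lines}, we keep the notation of Section~\ref{sec:rep}, put $\eta=10^{-6}$, and assume that
\begin{equation}\label{hyp}
m\ge2\text{ is an integer}\qquad\text{and}\qquad m^3\le\eta\theta .
\end{equation}

\begin{lemma}\label{small}
We have $\alpha\le2\eta$, \ $\kappa/n\le\eta$, \ $1-4\eta\le\gamma\le1+\eta$, and
\[
\frac nv\le\beta\le\beta+\frac{\kappa^2}{n(m-\alpha)}\le3\eta .
\]
\end{lemma}
{\bf Proof.}
By Theorem~\ref{mubound} we have $\mu\le2m^3(m-1)$, and by \eqref{par} we have $k-\theta\ge\theta(m-1)$. So $\alpha\le2m^3/\theta\le2\eta$. Clearly $\kappa/n\le\eta$, and the bounds on $\gamma$ follow. As $m-\alpha\ge m-1\ge1$, we have $n/v\le\beta$. Finally, $v>k\ge1+\theta m\ge n$, and hence
\[
\beta+\frac{\kappa^2}{n(m-\alpha)}\le\alpha+\frac\kappa n+\frac{m\kappa}{n}=\alpha+\frac{m^3-m}{n}\le3\eta .
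\]
This shows the lemma.
\qed

Fix an orthonormal basis $e_1,\dots,e_f$ of $U$, and write $F_i=F_{e_i}$ and $L_i=L_{e_i}$.

\begin{lemma}\label{ops}
The following hold:
\begin{enumerate}
\item[(1)] $\tr(L_aL_b)=\gamma\langle a,b\rangle$ for all $a,b\in U$.
\item[(2)] $\sum_{x\in V}L_x^2=\gamma nI$.
\item[(3)] For each vertex $x$, all eigenvalues of $L_x$ lie in $[-\alpha,1+\eta]$.
\item[(4)] For each symmetric $f\times f$ matrix $Y$,
\[
\sum_{z\in V}\langle\overline z,Y\overline z\rangle^2\le\frac{(n\tr Y)^2}{v}+\gamma n\tr (Y^2) .
\]
\end{enumerate}
\end{lemma}
{\bf Proof.}
(1): As $L_a=\frac1nZF_a$, we have $\tr(L_aL_b)=n^{-2}\langle F_a,HF_b\rangle=\gamma\langle a,b\rangle$.

(2): For $a\in U$, commutativity, \eqref{frame} and (1) give
\[
\sum_x\|L_xa\|^2=\sum_x\|L_a\overline x\|^2=n\tr (L_a^2)=\gamma n\|a\|^2 .
\]

(3): We have $-\alpha\le G_{xz}\le1$ for $z\ne x$, and $0\le G_{xx}\le m$. So for a unit vector $a$, equations \eqref{frame} and \eqref{LT} give
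\[
-\alpha\le\langle a,L_xa\rangle\le1+\frac{m-1}{n}\langle a,\overline x\rangle^2\le1+\frac\kappa n\le1+\eta .
\]

(4): The entries of $Z^*Y$ sum to $n\tr Y$, so the component of $Z^*Y$ along $\one$ has squared norm $(n\tr Y)^2/v$. Let $h$ be its component orthogonal to $\one$. Since $\kappa\le\gamma n$, we have $\|Zh\|^2=\langle h,Hh\rangle\le\gamma n\|h\|^2$. Therefore $\|h\|^2=\langle Y,Zh\rangle\le\sqrt{\gamma n}\,\|Y\|\|h\|$, that is, $\|h\|^2\le\gamma n\tr (Y^2)$.
\qed

Put $T_{ijp}=T(e_i,e_j,e_p)$, and define
\[
P_{ijrs}=\langle e_i\star e_j,\,e_r\star e_s\rangle=\sum_pT_{ijp}T_{rsp},\qquad
D=\sum_{i,j,r,s}(P_{ijrs}-P_{irjs})^2 .
\]
The Norton algebra is associative precisely when $D=0$. By Lemma~\ref{ops}(1), we have $\sum_{i,j}T_{ijp}T_{ijq}=\gamma\delta_{pq}$. Hence $\sum P_{ijrs}^2=\gamma^2f$, and
\begin{equation}\label{tet}
\sum_{i,j,r,s}P_{ijrs}P_{irjs}=\gamma^2f-\frac D2 .
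\end{equation}
The next lemma shows that $D$ is small in comparison with $f$. It is here that the exponent $3$ in \eqref{hyp} is essential.

\begin{lemma}\label{assoc}
We have $D\le12\eta f$.
\end{lemma}
{\bf Proof.}
Let $R_{ijrs}=\langle(I-E)(F_iF_j),F_rF_s\rangle$. Since $E(F_iF_j)=F_{e_i\star e_j}$, we have
\[
\sum_zF_i(z)F_j(z)F_r(z)F_s(z)=nP_{ijrs}+R_{ijrs}.
\]
The left-hand side is symmetric in all four indices. So $n(P_{ijrs}-P_{irjs})=R_{irjs}-R_{ijrs}$, and hence $n^2D\le4\|R\|^2$.

As $F_iF_j=Z^*(e_ie_j^{\top})$, the numbers $R_{ijrs}$ are the matrix entries of the operator $Z(I-E)Z^*$. Therefore, by \eqref{trace} and \eqref{bg},
\begin{align*}
\|R\|^2=\tr\bigl(((I-E)H)^2\bigr)&=\beta^2v^2+(v-1-f)\kappa^2\\
&\le n^2f\Bigl(\beta+\frac{\kappa^2}{n(m-\alpha)}\Bigr).
\end{align*}
By Lemma~\ref{small}, this is at most $3\eta n^2f$.
\qed

\section{Approximate idempotents}\label{sec:idem}
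For vertices $x$ and $y$, not necessarily distinct, let $w_{xy}=\overline x\star\overline y=L_x\overline y$. In a net with long lines, $w_{xy}$ is close to a unit vector representing the line through $x$ and $y$ whenever these are distinct collinear points. This suggests using the vectors $w_{xy}$ to look for lines in general. We first estimate their moments.

\begin{lemma}\label{moments}
With all sums taken over $(x,y)\in V\times V$, the following hold:
\begin{enumerate}
\item[(1)] $\sum w_{xy}w_{xy}^{\top}=\gamma n^2I$. In particular, $\sum\|w_{xy}\|^2=\gamma n^2f$.
\item[(2)] $\sum\|w_{xy}\|^4\le(1+8\eta)n^2f$.
\item[(3)] $\sum T(w_{xy},w_{xy},w_{xy})\ge(1-37\eta)n^2f$.
\end{enumerate}
\end{lemma}
{\bf Proof.}
(1): By \eqref{frame}, the sum equals $n\sum_xL_x^2$. Now apply Lemma~\ref{ops}(2).

(2): Fix $x$ and let $Y=L_x^2$, so that $\|w_{xy}\|^2=\langle\overline y,Y\overline y\rangle$. By Lemma~\ref{ops}(1) and (3), we have $\tr Y=\gamma(m-\alpha)$ and $\tr (Y^2)\le(1+\eta)^2\gamma(m-\alpha)$. So Lemma~\ref{ops}(4) gives
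\[
\sum_y\|w_{xy}\|^4\le\gamma^2\bigl(\beta+(1+\eta)^2\bigr)n(m-\alpha)\le(1+8\eta)\,n(m-\alpha).
\]
Summing over $x$ and using \eqref{trace}, we obtain (2).

(3): Fix $x$. Let $X_1,X_2,X_3$ be the operators on $U\otimes U\otimes U$ that act as $L_x$ on the first, second and third factor, respectively, and as the identity on the other two. Since $\sum_y\overline y\otimes\overline y\otimes\overline y=nT$, we have
\begin{equation}\label{third}
\sum_yT(w_{xy},w_{xy},w_{xy})=n\langle T,X_1X_2X_3T\rangle .
\end{equation}
For real numbers $t_1,t_2,t_3\le1+\eta$,
\begin{align*}
t_1^3+t_2^3+t_3^3-3t_1t_2t_3&=\tfrac12(t_1+t_2+t_3)\sum_{i<j}(t_i-t_j)^2\\
&\le\tfrac32(1+\eta)\sum_{i<j}(t_i-t_j)^2 .
\end{align*}
The operators $X_1,X_2,X_3$ are symmetric and commute, so they have a common orthonormal basis of eigenvectors. By Lemma~\ref{ops}(3), the inequality therefore holds for the associated quadratic forms when $t_i$ is replaced by $X_i$. Evaluating at $T$ and using the symmetry of $T$, we find
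\begin{equation}\label{amgm}
\langle T,X_1X_2X_3T\rangle\ge\langle T,X_1^3T\rangle-\tfrac32(1+\eta)\|(X_1-X_2)T\|^2 .
\end{equation}

We now sum the two terms on the right over $x$. As $L_x=\sum_iF_i(x)L_i$, we have
\[
(X_1T)_{jrs}=\sum_iF_i(x)P_{ijrs},\qquad (X_2T)_{jrs}=\sum_iF_i(x)P_{irjs}.
\]
The functions $F_i$ are pairwise orthogonal with squared norm $n$, and so
\[
\sum_x\|(X_1-X_2)T\|^2=nD .
\]
Next, Lemma~\ref{ops}(1) gives $\langle T,X_1^3T\rangle=\gamma\tr (L_x^3)$. By \eqref{LT} and \eqref{tet},
\begin{align*}
\sum_x\tr (L_x^3)&=n\sum_{i,j,p}T_{ijp}\tr(L_iL_jL_p)
=n\sum_{i,j,p,q,r,s}T_{ijp}T_{irq}T_{jqs}T_{psr}\\
&=n\sum_{i,j,r,s}P_{ijrs}P_{irjs}=n\Bigl(\gamma^2f-\frac D2\Bigr).
\end{align*}
Combining these identities with \eqref{third}, \eqref{amgm} and Lemmas~\ref{small} and~\ref{assoc}, we conclude that the sum in (3) is at least
\[
n^2\bigl(\gamma^3f-2(1+\eta)D\bigr)\ge\bigl(1-12\eta-24\eta(1+\eta)\bigr)n^2f\ge(1-37\eta)n^2f .
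\]
This shows (3).
\qed

\begin{proposition}\label{idem}
There is a random unit vector $u\in U$, taking finitely many values, with the following properties:
\begin{enumerate}
\item[(1)] $\Ex\langle u,a\rangle^2\le2/f$ for every unit vector $a\in U$.
\item[(2)] Every value of $u$ satisfies $\|F_u^2-F_u\|^2\le172\eta n$.
\end{enumerate}
\end{proposition}
{\bf Proof.}
Choose $(x,y)$ with probability $\|w_{xy}\|^2/(\gamma n^2f)$, and put $u_0=w_{xy}/\|w_{xy}\|$. By Lemma~\ref{moments}(1), this is a probability distribution and $\Ex\langle u_0,a\rangle^2=1/f$ for every unit vector $a$.

Let $\tau=\max\{T(u_0,u_0,u_0),0\}$. By the Cauchy--Schwarz inequality and Lemma~\ref{moments},
\[
(1-37\eta)^2n^4f^2\le\Bigl(\sum\|w_{xy}\|^4\Bigr)\cdot\gamma n^2f\,\Ex(\tau^2)\le(1+8\eta)(1+\eta)n^4f^2\,\Ex(\tau^2).
\]
Hence $\Ex(\tau^2)\ge1-83\eta$. On the other hand, we always have
\[
\tau^2\le\langle u_0,L_{u_0}u_0\rangle^2\le\tr (L_{u_0}^2)=\gamma\le1+\eta .
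\]
So $1+\eta-\tau^2$ is nonnegative with mean at most $84\eta$. By Markov's inequality, it is at most $168\eta$ with probability at least $\frac12$. On this event $\tau^2\ge1-167\eta$, and thus $\tau\ge1-84\eta$.

Let $u$ be $u_0$ conditioned on this event. Then (1) holds. For every value of $u$, we have $\sum_zF_u(z)^2=n$ and $\sum_zF_u(z)^3\ge(1-84\eta)n$. Lemma~\ref{ops}(4) with $Y=uu^{\top}$ and Lemma~\ref{small} give
\[
\sum_zF_u(z)^4\le\frac{n^2}{v}+\gamma n\le(1+4\eta)n .
\]
Therefore $\|F_u^2-F_u\|^2\le\bigl(1+4\eta-2(1-84\eta)+1\bigr)n=172\eta n$.
\qed

\section{Quasi-lines and a bound on $\mu$}\label{sec:lines}
Let $u$ be a value of the random vector in Proposition~\ref{idem}. Define
\[
S_u=\{z\in V\mid F_u(z)>\tfrac12\},\qquad
\ell_u=\{z\in S_u\mid F_u(z)\ge0.9\text{ and }(E\one_{S_u})(z)\ge0.9\}.
\]
We call $\ell_u$ a \emph{quasi-line}. It need not be a clique, but the next two lemmas show that it has the properties of a line that we require.

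\begin{lemma}\label{quasi}
The following hold:
\begin{enumerate}
\item[(1)] $\|\one_{S_u}-F_u\|\le0.027\sqrt n$.
\item[(2)] $0.8n\le|\ell_u|\le|S_u|\le1.06n$.
\item[(3)] Any two distinct vertices of $\ell_u$ have at least $0.73n$ common neighbours in $S_u$.
\end{enumerate}
\end{lemma}
{\bf Proof.}
Write $S=S_u$ and $F=F_u$. On $S$ we have $|F|\ge\frac12$, and outside $S$ we have $|F-1|\ge\frac12$. So $|\one_S-F|\le2|F^2-F|$ pointwise, and
\[
\|\one_S-F\|^2\le688\eta n\le0.0007n .
\]
This shows (1). Since $\|F\|^2=n$, it also shows that $0.94n\le|S|\le1.06n$.

The vector $E\one_S$ is the point of the $\theta$-eigenspace closest to $\one_S$, so $\|\one_S-E\one_S\|^2\le0.0007n$ as well. Thus each of the two conditions defining $\ell_u$ fails for at most $0.07n$ vertices of $S$. This shows (2).

Let $z\in\ell_u$ have $d$ neighbours in $S$. Then $0.9n\le(G\one_S)(z)=d+m-\alpha|S|$, so $d\ge0.9n-m$. Two vertices of $\ell_u$ therefore have at least $2(0.9n-m)-1.06n\ge0.73n$ common neighbours in $S$.
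\qed

Item~(1) below is the analogue for quasi-lines of the restriction on two intersecting cliques in \cite[Section~3]{lk}.

\begin{lemma}\label{meet}
Let $u$ and $u'$ be two values of the random vector in Proposition~\ref{idem} with $\langle u,u'\rangle\le\frac14$. Then the following hold:
\begin{enumerate}
\item[(1)] $|\ell_u\cap\ell_{u'}|\le4m$.
\item[(2)] If $\mu\le n/10$, then $|\ell_u\cap\ell_{u'}|\le1$.
\end{enumerate}
\end{lemma}
{\bf Proof.}
(1): Let $c=|\ell_u\cap\ell_{u'}|$, and let $\sigma$ be the sum of the vectors $\overline z$ with $z\in\ell_u\cap\ell_{u'}$. The diagonal entries of $G$ are at most $m$ and its other entries are at most $1$, so $\|\sigma\|^2\le c(c+m-1)$. Moreover, $\langle\sigma,u+u'\rangle\ge1.8c$ and $\|u+u'\|^2\le2.5$. The Gram matrix of $\sigma$ and $u+u'$ is positive semidefinite, and hence
\[
3.24c^2\le2.5c(c+m-1).
\]
It follows that $c\le4m$.

(2): By Lemma~\ref{quasi}(1),
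\[
|S_u\cap S_{u'}|=\langle\one_{S_u},\one_{S_{u'}}\rangle\le\bigl(\langle u,u'\rangle+2\cdot0.027+0.027^2\bigr)n\le0.31n .
\]
Suppose that $\ell_u\cap\ell_{u'}$ contains two distinct vertices. By Lemma~\ref{quasi}(3), they have at least $2\cdot0.73n-0.31n=1.15n$ common neighbours. But \eqref{par} gives $\max\{\lambda,\mu\}\le\mu+n\le1.1n$, a contradiction.
\qed

A partial geometry with $m$ lines through each point has $\mu\le m^2$. By counting the intersections of quasi-lines in two ways, we recover this inequality up to a factor $2$.

\begin{theorem}\label{musmall}
Let $\Gamma$ be a primitive strongly regular graph with distinct eigenvalues $k>\theta>-m$, where $m\ge350$ is an integer. If $\theta\ge10^6m^3$, then $\mu\le2m^2$.
\end{theorem}
{\bf Proof.}
Assumption~\eqref{hyp} holds. Put $B=1$ if $\mu\le n/10$, and $B=4m$ otherwise. Let $u$ and $u'$ be independent copies of the random vector in Proposition~\ref{idem}. For $z\in V$, let $p_z$ be the probability that $z\in\ell_u$. By the Cauchy--Schwarz inequality and Lemma~\ref{quasi}(2),
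\[
\Ex|\ell_u\cap\ell_{u'}|=\sum_zp_z^2\ge\frac1v\Bigl(\sum_zp_z\Bigr)^2\ge0.64\,\frac{n^2}{v}.
\]
On the other hand, $\Ex\langle u,u'\rangle^2\le2/f$, so the event $\langle u,u'\rangle>\frac14$ has probability at most $32/f$. By Lemmas~\ref{quasi}(2) and~\ref{meet}, and by \eqref{trace},
\[
\Ex|\ell_u\cap\ell_{u'}|\le B+\frac{32}{f}\cdot1.06n\le B+\frac{34}{m-\alpha}\cdot\frac{n^2}{v}\le B+0.1\,\frac{n^2}{v}.
\]
Hence $0.54n^2\le Bv$. By \eqref{par} and Theorem~\ref{mubound}, we have $k\le2m^4+\theta m\le1.01nm$. As $\theta\ge m$, we also have $v\mu\le k^2\le1.03n^2m^2$. Therefore
\[
\mu\le2Bm^2 .
\]
If $\mu>n/10$, this gives $\theta<n<10\mu\le80m^3$, contrary to our assumption. So $B=1$, and the theorem follows.
\qed

\section{The twisted Grassmann graphs of diameter two}\label{sec:twisted}
In this section, we prove Proposition~\ref{sharp}. The construction is that of \cite{dk}, written in dual form, and we include the verification for completeness.

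\medskip\noindent
{\bf Proof of Proposition~\ref{sharp}.}
The Grassmann graph $J_q(5,2)$ has as vertices the lines of $PG(4,q)$, two lines being adjacent when they meet. It is a primitive strongly regular graph with $v$, $k$, $\theta$ and $m$ as in the proposition, and with $\lambda=q^3+2q^2+q-1$ and $\mu=(q+1)^2$.

Fix a point $p$. Let $\Gamma$ be obtained from $J_q(5,2)$ by deleting the $q^3+q^2+q+1$ lines through $p$ and adding the $q^3+q^2+q+1$ hyperplanes through $p$. The hyperplanes are made pairwise adjacent, and a hyperplane is adjacent to the remaining lines that it contains.

We check that $\Gamma$ has the same parameters. A line $\ell$ not through $p$ loses $q+1$ neighbours and gains $q+1$. Two such lines $\ell,\ell'$ lose $q+1$, $1$ or $0$ common neighbours, according as the planes $\langle p,\ell\rangle$ and $\langle p,\ell'\rangle$ coincide, meet in a line, or meet only in $p$. In each case they gain the same number. The remaining counts are as follows, with lines counted first and hyperplanes second.
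\begin{itemize}
\item A hyperplane has $q^2(q^2+q+1)+(q^3+q^2+q)=k$ neighbours.
\item Two hyperplanes have $q^2+(q^3+q^2+q-1)=\lambda$ common neighbours.
\item A hyperplane and a line in it have $(q+1)(q^2+q-1)+q=\lambda$ common neighbours.
\item A hyperplane and a line not in it have $(q^2+q)+(q+1)=\mu$ common neighbours.
\end{itemize}

Now consider a clique of $\Gamma$ containing a hyperplane $\Pi$ and a line $\ell\subset\Pi$. It contains at most $q+1$ hyperplanes. Its lines lie in $\Pi$ and meet pairwise, so they are concurrent or coplanar, and there are at most $q^2+q+1$ of them. The clique thus has order at most
\[
q^2+2q+2<q^3+q^2+q+1=1+k/m .
\]
Hence $\Gamma$ is neither a Latin square graph nor a Steiner graph.
\qed

\section{Proof of Theorem~\ref{main}}\label{sec:proof}
{\bf Proof of Theorem~\ref{main}.}
Conference graphs satisfy (3). So we may assume that $\Gamma$ is exceptional and is not a conference graph. Then $m\ge2$ is an integer, and \eqref{claw2} holds.

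Suppose that $\theta>10^6m^3$. By \eqref{claw2} and Theorem~\ref{mubound}, we have $10^6m^3<4m\mu<8m^5$, and hence $m\ge350$. Now Theorem~\ref{musmall} gives $\mu\le2m^2$. Applying \eqref{claw2} again, we find $\theta<8m^3$, a contradiction. Therefore $\theta\le10^6m^3$.

By \eqref{par} and Theorem~\ref{mubound}, it follows that $k\le(10^6+2)m^4$. Finally, \eqref{par} and \eqref{claw2} give
\[
v=(k+m)\Bigl(1+\frac{\theta(m-1)}{\mu}\Bigr)\le4m^2(k+m)\le5\cdot10^6m^6 .
\]
So (3) holds.
\qed

\noindent
{\bf Proof of Corollary~\ref{eig}.}
We have $\theta m<k$ by \eqref{par}. So Theorem~\ref{main} gives $\theta^4\le10^6(\theta m)^3\le10^6k^3$ and $v\theta^6\le5\cdot10^6k^6$. This shows the bound on $\theta$.

The bound on $m$ is clear for the pentagon. In all other cases $\theta\ge1$ and $m\ge2$. Applying Theorem~\ref{main} to the complement, we obtain $m/2\le m-1\le10^6(2\theta)^3$ and $v\le5\cdot10^6(2\theta)^6$. Hence $m^4\le16\cdot10^6k^3$ and $vm^6\le5\cdot10^6(2k)^6$, which shows the bound on $m$.
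\qed

\noindent
{\bf Proof of Corollary~\ref{local}.}
A local graph of $\Gamma$ has $k$ vertices, and by \cite[Theorem~4.4.3]{bcn} none of its eigenvalues is less than $-b-1$. The result now follows from Theorem~\ref{main}.
\qed

\end{document}
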